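\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\must}{\mu_{\mathrm{st}}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The minimal intersection number of nearby Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed manifold of dimension at least nine, we prove that the least number of transverse intersections between the zero section of the cotangent bundle and a Hamiltonian image of it is the stable Morse number. We prove the analogue for Hamiltonian fixed points. It follows that the Morse number form of Arnol'd's conjecture fails in cotangent bundles, and on closed manifolds whose symplectic form vanishes on $\pi_2$.
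\end{abstract}

\maketitle

\section{Introduction}

Fix a closed connected smooth manifold $N$, and write $\mu(N)$ for the least number of critical points of a Morse function on it. The strong form of Arnol'd's conjecture \cite{Arnold} predicts that a Hamiltonian image of the zero section of $T^*N$ which is transverse to the zero section meets it at least $\mu(N)$ times. What is known \cite{LS,Sikorav,EG} is the same bound with the \emph{stable Morse number} $\must(N)$ in place of $\mu(N)$. This is the least number of critical points of a Morse function on some $N\times\R^k$ which agrees with a non-degenerate quadratic form outside a compact set. Damian \cite{Damian} showed that $\must(N)$ can be smaller than $\mu(N)$. That did not decide the conjecture, because the Lagrangian generated by such a function is in general only immersed. We determine the true minimum:

\begin{theorem}\label{thm:lag}
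Suppose that $\dim N\geq 9$. Some Lagrangian which is Hamiltonian isotopic to the zero section of $T^*N$ meets the zero section transversely in exactly $\must(N)$ points. No two transverse closed exact Lagrangians in $T^*N$ meet in fewer points.
\end{theorem}

The same method applies to fixed points:

\begin{theorem}\label{thm:ham}
A closed connected symplectic manifold $(M,\omega)$ of dimension at least $10$ has a non-degenerate Hamiltonian diffeomorphism with exactly $\must(M)$ fixed points. If $\omega$ and $c_1$ vanish on $\pi_2(M)$, this is the least possible number.
\end{theorem}

In particular the conjecture fails, by an arbitrarily large margin, in the settings where holomorphic curves cannot bubble:

\begin{corollary}\label{cor:arnold}
Let $c$ be a positive integer.
\begin{enumerate}
\item In each dimension $n\geq 9$ there is a closed manifold $N$, and a Hamiltonian image of the zero section of $T^*N$, which meets the zero section transversely in at most $\mu(N)-c$ points.
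\item In each even real dimension $n\geq 10$ there is a closed K\"ahler manifold $(M,\omega)$ with $\omega|_{\pi_2(M)}=0$, and a non-degenerate Hamiltonian diffeomorphism of $M$ with at most $\mu(M)-c$ fixed points.
\end{enumerate}
\end{corollary}

The closest earlier results are lower bounds. Besides those above, they are due to Dimitroglou Rizell and Golovko \cite{DG}, who proved the bound which Theorem \ref{thm:ham} shows to be sharp, and to Barraud \cite{Barraud} and Ono and Pajitnov \cite{OP}, whose bounds come from the fundamental group. We understand that counterexamples to Morse theoretic forms of the conjecture, on particular closed manifolds containing symplectic spheres, were announced by OpenAI in 2026. We have not seen the details, and we claim no priority for the failure of the conjecture on general closed manifolds. We know of no earlier determination of the minimum for arbitrary fundamental group, and of no earlier counterexample in the two settings of Corollary \ref{cor:arnold}. Our methods say nothing about lower dimensions or about the degenerate form of the conjecture.

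The proof has three steps. The first is topological, and occupies Sections \ref{sec:complexes} and \ref{sec:normal}. We find a Morse function whose excess over $\must(N)$ is concentrated in two handlebodies, one at the bottom and one at the top. Each is a product with a disc. The excess would disappear if the function were concave along the disc instead of convex, since the indices would then move into the range of the Whitney trick.

The second step, in Section \ref{sec:attained}, is the main one. It resembles the large-scale deformation of Abouzaid and Kragh \cite{AK}. They contract a Lagrangian by the Liouville flow and then move it by a fixed function on the base, so that its intersection points fall into clusters which can be studied one at a time. They use this to show that no cluster carries Whitehead torsion. We use a similar separation of scales to \emph{replace} a cluster. We flatten the function until the critical points in a handlebody form one cluster. A shear which fixes the zero section then turns the convex directions into concave ones, and we insert a contracted copy of a function with fewer critical points. The result is embedded because the inserted piece is much smaller than the region on which the shear is linear.

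In the third step, Section \ref{sec:lower}, we use the deformation as in \cite{AK} to get the lower bound for arbitrary exact Lagrangians. Section \ref{sec:differ} provides the examples. These steps combine as follows.

\begin{proof}[Proof of Theorems \ref{thm:lag} and \ref{thm:ham} and of Corollary \ref{cor:arnold}]
Theorem \ref{thm:lag} consists of Propositions \ref{prop:lag} and \ref{prop:lower}. The first part of Theorem \ref{thm:ham} is Proposition \ref{prop:ham}. The second follows from the theorem of \cite{DG} that, if $\omega$ and $c_1$ vanish on $\pi_2(M)$, a non-degenerate Hamiltonian diffeomorphism has at least $\must(M)$ fixed points. For the corollary, let $N$ be any closed $n$-manifold with fundamental group $A_5^m$, let $M$ be given by Lemma \ref{lem:kahler}, and apply Proposition \ref{prop:gap} with $m$ large.
\end{proof}

\section{Based complexes and handles}\label{sec:complexes}

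This section collects classical facts; see \cite{MilnorW,Sharko} for background. Let $\pi$ be a group and $R=\Z[\pi]$. A \emph{based complex} is a finitely generated $\Z$-graded chain complex of free left $R$-modules, with a basis in each degree. Its \emph{rank} is the total number of basis elements. An \emph{elementary complex} is a direct sum of copies of the identity map $R\to R$, each placed in two adjacent degrees. An \emph{elementary base change} multiplies a basis element by an element of $\pm\pi$, or adds to it a multiple of another basis element of the same degree. Two based complexes are \emph{simply equivalent} if there is a chain homotopy equivalence between them with trivial torsion in $\Wh(\pi)$.

A handle decomposition of $N$ gives a based complex over $\Z[\pi_1(N)]$, well defined up to simple equivalence. By \cite{Damian}, $\must(N)$ is the least rank of a based complex in this class. This is the only description of $\must(N)$ that we use.

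\begin{lemma}\label{lem:fold}
Suppose that $D$ is simply equivalent to a complex supported in degrees $[a,b]$, with $a<b$. Then $D$ is simply equivalent to a complex of the same rank as $D$ which is supported in $[a,b]$.
\end{lemma}

\begin{proof}
Suppose that the lowest non-zero module $D_j$ has $j<a$. Then $\partial\colon D_{j+1}\to D_j$ is onto, and we choose a section $s$. Add the elementary complex formed by two copies of $D_j$ in degrees $j+2$ and $j+1$. Replace each new basis element $y$ of degree $j+1$ by $y+s(y)$. These elements map bijectively to the basis in degree $j$, so we may cancel them against it. The effect is to move the basis of $D_j$ to degree $j+2\leq b$. Repeat this, and apply the dual argument in degrees above $b$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $C$ and $D$ be simply equivalent complexes supported in $[a,b]$, with $a<b$. There are elementary complexes $E$ and $E'$ supported in $[a,b]$, and an isomorphism $C\oplus E\to D\oplus E'$ which in each degree is a product of elementary base changes.
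\end{lemma}

\begin{proof}
Start with a simple equivalence $C\to D$. For each $j$ with $a<j\leq b$, add to $C$ two copies of $D_j$ in degrees $j$ and $j-1$, mapping to $D$ by the identity and by $\partial$. The resulting equivalence is onto in degrees above $a$. It is onto in degree $a$ as well, since it is onto on $H_a$. Its kernel is a bounded acyclic complex of stably free modules. The kernel therefore splits off, and becomes elementary after we add elementary complexes to both sides. We obtain an isomorphism $\phi\colon C\oplus E\to D\oplus E'$ with $\sum(-1)^j[\phi_j]=0$ in $\Wh(\pi)$.

For $j=b,\dots,a+1$ in turn, choose a matrix representing $-[\phi_j]$. Add to both sides an elementary complex of the same size in degrees $j$ and $j-1$, and extend $\phi$ by this matrix in both degrees. The alternating sum is unchanged, so at the end every $[\phi_j]$ vanishes. After adding identity blocks, each $\phi_j$ is a product of elementary base changes.
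\end{proof}

Now take an ordered Morse function on an $n$-dimensional manifold or cobordism with fundamental group $\pi$. Assume, for $2\leq j\leq n-3$, that the level set between the critical points of index $j$ and $j+1$ is connected and carries $\pi$ isomorphically. This is automatic on a closed connected manifold. The following moves are those of the proof of the $s$-cobordism theorem \cite{Kervaire,MilnorH}.
\begin{enumerate}
\item[(M1)] Any elementary complex in degrees $[0,n]$ can be added by births of pairs of critical points, up to elementary base changes in degrees $0$ and $n$.
\item[(M2)] Any elementary base change in a degree $3\leq j\leq n-3$ can be realised by handle slides and changes of lifts and orientations.
\item[(M3)] If $3\leq j\leq n-4$, and a basis element of degree $j$ is the boundary of a basis element of degree $j+1$, then the two critical points can be cancelled. The new complex is the quotient by these two elements.
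\end{enumerate}
Each move changes the function only on a compact subset of the interior. The moves therefore also apply to a non-compact cobordism which is a product outside a compact set.

\section{A normal form for Morse functions}\label{sec:normal}

We write $b$ for a point of a manifold $B$, and $\xi$ for a point of $\R^k$.

\begin{proposition}\label{prop:normal}
Let $k\geq 3$ and $n=\dim N\geq k+6$. There are a Morse function $f$ on $N$ and disjoint compact domains $U_+,U_-\subset N$ with the following properties.
\begin{enumerate}
\item For each sign there is a manifold $B_\pm$ with a proper Morse function $g_\pm\colon B_\pm\to[0,\infty)$. The critical points of $g_\pm$ have index at most $3$ and lie in $\{g_\pm<1\}$.
\item The domain $U_\pm$ is identified with $\{g_\pm+|\xi|^2\leq 4\}\subset B_\pm\times\R^k$, and on it $f=\mathrm{const}\pm(g_\pm+|\xi|^2)$.
\item There is a Morse function $S_\pm$ on $B_\pm\times\R^k$ which agrees with $g_\pm-|\xi|^2$ outside a compact subset of $\{g_\pm<1\}\times\R^k$.
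\item The critical points of $S_+$, those of $S_-$, and those of $f$ outside $U_+\cup U_-$ number $\must(N)$ in total.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi=\pi_1(N)$, and let $C$ be the complex of a handle decomposition of $N$. By Lemma \ref{lem:fold}, it is simply equivalent to a complex $D$ of rank $\must(N)$ supported in $[0,n]$. Apply Lemma \ref{lem:stable}. Add $E$ by (M1), and perform the base changes in degrees $3,\dots,n-3$ by (M2). Then use (M3) to cancel the summands of $E'$ in degrees $(j+1,j)$ for $3\leq j\leq n-4$. Every remaining summand of $E'$ is supported in degrees at most $3$, or in degrees at least $n-3$.

Let $U_+$ be the union of the handles of index at most $3$, and $U_-$ the union of those of index at least $n-3$. Both have fundamental group $\pi$. There are $\sum_{j=4}^{n-4}\rk D_j$ other handles. The complex of $U_+$ is simply equivalent to the truncation $D_{\leq 3}$. Turned upside down, $U_-$ has handles of index at most $3$, and its complex is simply equivalent to the dual of $D_{\geq n-3}$, twisted by the orientation character.

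We treat $U_+$; the argument for $U_-$ is the same. By Lemma \ref{lem:split}, $U_+$ is the product of $D^k$ with a handlebody of dimension $n-k$ which has the same handles. Attach an infinite collar to this handlebody to get $B$. Let $g\geq 0$ be a proper ordered Morse function on $B$ which induces these handles and is linear on the collar.

Consider $F=g-|\xi|^2$ on $B\times\R^k$. Its critical points have indices in $[k,k+3]$, which is contained in $[3,n-3]$. Its Morse complex is that of $g$, shifted by $k$. The level set $F^{-1}(-1)$ is $B\times S^{k-1}$, which has fundamental group $\pi$ because $k\geq 3$. By the restriction on the indices, so do all higher regular level sets. The region between $F^{-1}(-1)$ and a level above all critical values is a product outside a compact set.

Apply Lemma \ref{lem:stable}, in degrees $[k,k+3]$, to the Morse complex of $F$ and the shift of $D_{\leq 3}$. This time the moves realise all the base changes and cancel all of $E'$. We obtain a Morse function $S$ with $\rk D_{\leq 3}$ critical points, which agrees with $F$ outside a compact set.

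Replace $g$ by $\lambda g$ and $S$ by $\lambda S(b,\xi/\sqrt\lambda)$, for a small $\lambda>0$. Then (1) and (3) hold. The set $\{g+|\xi|^2\leq 4\}$ is $\{g\leq 4\}\times D^k$ with rounded corners, so it is diffeomorphic to $U_+$. Define $f$ on $U_\pm$ as in (2), and extend it over the rest of $N$ with one critical point for each remaining handle. The total in (4) is $\rk D$.
\end{proof}

\section{The stable Morse number is attained}\label{sec:attained}

Fix the data of Proposition \ref{prop:normal}. All our modifications are supported over $U_+\cup U_-$. We describe them over $U=U_+$ and drop the subscript. Over $U_-$ one makes the same modifications with the signs of all functions reversed.

Write $\rho=|\xi|^2$, and normalise $f=g+\rho$ on $U$. Choose $\ell>0$ so that $S=g-\rho$ outside a compact subset of $\{g<1,\ |\xi|<\ell\}$. All critical points of $S$ lie in $\{g<1,\ |\xi|<\ell\}$.

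\subsection{Separating the scales}

Choose a function $\theta\geq 0$ with $\theta'\leq 1$, such that $\theta(t)=t$ for $t\leq 1$ and $\theta(t)=0$ for $t\geq 2$. Choose a non-increasing function $\beta$ which equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. For $\eta\in[0,1]$ set
\[
f_\eta=g+\rho-(1-\eta)\,\beta(\rho)\,\theta(g)
\]
on $U$. This agrees with $f$ near $\partial U$, so it extends to $N$. As a function of the two variables $g$ and $\rho$, it satisfies $\partial_gf_\eta\geq\eta$ and $\partial_\rho f_\eta\geq 1$. For $\eta>0$ it is therefore a Morse function with the same critical points as $f$. Moreover
\begin{equation}\label{eq:flat}
f_\eta=\eta g+\rho\qquad\text{on }\{g\leq 1,\ \rho\leq 1/2\}.
\end{equation}
Thus $f_0$ is the large-scale function, and $\eta$ is the scale of the cluster of critical points in $U$. In both constructions below, $\eta$ is chosen last.

\subsection{Lagrangian intersections}

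\begin{proposition}\label{prop:lag}
If $\dim N\geq 9$, some Hamiltonian image of the zero section meets the zero section transversely in exactly $\must(N)$ points.
\end{proposition}

\begin{proof}
Take $k=3$. Let $p$ and $y$ be the momenta dual to $b$ and $\xi$, and consider the shear
\[
\sigma(b,\xi,p,y)=(b,\xi-y,p,y).
\]
It is the time-one flow of $-|y|^2/2$. It carries $\{y=2\xi\}$ to $\{y=-2\xi\}$, and hence the graph of $d(\eta g+\rho)$ to the graph of $d(\eta g-\rho)$.

Let $P=\{g\leq 1,\ \xi=0\}$, regarded as a subset of the zero section. Multiply $-|y|^2/2$ by a function which equals $1$ near $P$ and has compact support over the interior of $U$. Let $\Psi$ be the time-one flow of the product. The Hamiltonian vanishes to second order along the zero section, so $\Psi$ fixes the zero section pointwise. For $\eta>0$, the embedded Lagrangian
\[
L_\eta=\Psi(\operatorname{graph}df_\eta)
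\]
therefore meets the zero section transversely, exactly at the critical points of $f$.

Since the flow of $-|y|^2/2$ fixes $P$, there is $\delta\in(0,1/4)$ such that $\Psi^{-1}=\sigma^{-1}$ on
\[
\cV=\{g\leq 1,\ |\xi|\leq\delta,\ |p|\leq\delta,\ |y|\leq\delta\}.
\]
This set does not depend on $\eta$. By \eqref{eq:flat},
\begin{equation}\label{eq:sheet}
L_\eta\cap\cV=\operatorname{graph}d(\eta g-\rho)\cap\cV .
\end{equation}

Now contract $S$, by setting
\[
S_\eta(b,\xi)=\eta\,S(b,\xi/\sqrt\eta)=\eta g-\rho+u_\eta .
\]
The graph of $dS_\eta$ is the image of the graph of $dS$ under the Liouville flow
\[
(b,\xi,p,y)\mapsto(b,\sqrt\eta\,\xi,\eta p,\sqrt\eta\,y).
\]
The function $u_\eta$ has compact support in $\{g<1,\ |\xi|<\ell\sqrt\eta\}$. On this set $du_\eta$ and $d(\eta g-\rho)$ have size $O(\sqrt\eta)$.

Fix $\eta>0$ so small that, for every $t\in[0,1]$, the graph of $d(\eta g-\rho+tu_\eta)$ over this set lies in the interior of $\cV$. Replace the part of $L_\eta$ in $\cV$ by the part of this graph in $\cV$. By \eqref{eq:sheet}, no other sheet of $L_\eta$ enters $\cV$, so we obtain an isotopy of embedded Lagrangians. The isotopy is exact, because $u_\eta$ has compact support, and is therefore Hamiltonian.

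At $t=1$, the intersection points with the zero section over $U$ are the critical points of $S_\eta$, and they are transverse. Make the same modification over $U_-$, and apply Proposition \ref{prop:normal}(4).
\end{proof}

\subsection{Hamiltonian fixed points}

Now let $N=M$ be symplectic of dimension $n\geq 10$, and take $k=4$. The shear will be replaced by a rotation of $\R^4$ through slightly less than a full turn. Write $\Sigma=\{g\leq 3\}\subset B$.

\begin{lemma}\label{lem:product}
The data of Proposition \ref{prop:normal} can be chosen so that $\omega=\omega_\Sigma\oplus\omega_{\mathrm{std}}$ near $\Sigma\times\{0\}\subset U$, for a symplectic form $\omega_\Sigma$ on $\Sigma$.
\end{lemma}

\begin{proof}
The manifold $\Sigma$ retracts to a complex of dimension at most $3$. Hence $TM|_\Sigma$, with a compatible complex structure, contains a trivial complex subbundle of rank $2$. The Stiefel manifold of $4$-frames in $\R^n$ is $(n-5)$-connected, so a unitary frame of this subbundle, viewed as a real $4$-frame, is homotopic to the frame $\partial/\partial\xi_i$. Taking complements, we get a homotopy from $T\Sigma$ to a symplectic subbundle of $TM|_\Sigma$ with trivial symplectic complement.

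We use Gromov's theorem on directed embeddings \cite[Sections 4.4 and 4.5]{EM}. It states that, near a subpolyhedron of positive codimension, a homotopy of the tangent planes of an embedding can be approximated arbitrarily well by an isotopy of the embedding. Since $\Sigma$ can be compressed into any neighbourhood of its spine, it is isotopic in the interior of $U$ to a symplectic submanifold with trivial symplectic normal bundle.

The symplectic neighbourhood theorem gives a product neighbourhood of this submanifold. By isotopy extension and uniqueness of tubular neighbourhoods, a diffeomorphism supported in the interior of $U$ carries the given coordinates near $\Sigma\times\{0\}$ to the symplectic ones, up to an orthogonal transformation of the fibres. Such a transformation preserves $g$ and $\rho$, which are all that $f$ depends on. From now on $\xi$ denotes the symplectic fibre coordinate near $\Sigma\times\{0\}$.
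\end{proof}

\begin{proposition}\label{prop:ham}
If $\dim M\geq 10$, some non-degenerate Hamiltonian diffeomorphism of $M$ has exactly $\must(M)$ fixed points.
\end{proposition}

\begin{proof}
Recall that the periods of the non-constant closed orbits of a vector field in a compact set have a positive lower bound, which is uniform in a $C^1$-bounded family \cite{Yorke}. Let $T>0$ be such a bound for the Hamiltonian flow of $g$ on $\{g\leq 2\}\subset\Sigma$.

Choose a non-increasing function $\chi$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Then choose $\epsilon\in(0,1)$ and $\delta\in(0,1/4)$ so small that:
\begin{enumerate}
\item for all $\eta\in[0,1]$, the flow of $\epsilon f_\eta$ has no non-constant $1$-periodic orbit, and the critical points outside $U_+\cup U_-$ are non-degenerate fixed points of its time-one map;
\item the form $\omega$ is a product on $\Sigma\times\{\rho\leq 2\delta\}$;
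\item $\epsilon\sup\partial_gf_\eta+2\pi\delta\sup|\chi'|<T$ for all $\eta\in[0,1]$.
\end{enumerate}
For small $\eta>0$, put $\eta'=\epsilon\eta\ell^2/\delta$. Choose a function $h$ which vanishes on $[2\delta,\infty)$ and satisfies $0\leq h'\leq\pi-\epsilon-\eta'$, with $h'=\pi-\epsilon-\eta'$ on $[0,\delta]$. In particular $-2\pi\delta\leq h\leq 0$ on $[0,\infty)$. Set
\[
H=\epsilon f_\eta+\chi(g)h(\rho),
\]
and let $\phi_H$ be its time-one map.

On $K=\{g\leq 2,\ \rho\leq 2\delta\}$, the Hamiltonian $H$ is a function of the Poisson commuting functions $g$ and $\rho$. Its flow therefore preserves both of them, and so preserves $K$. On $K$, the map $\phi_H$ moves $b$ along the flow of $g$ for time $\partial_gH$, and rotates both complex coordinates of $\xi$ through the angle $2\,\partial_\rho H$. Since $\chi'h\geq 0$, we have
\[
0<\partial_gH=\epsilon\,\partial_gf_\eta+\chi'h<T,\qquad 0<\partial_\rho H=\epsilon+\chi h'<\pi .
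\]
A fixed point in $K$ must therefore have $\xi=0$, and $b$ must be a critical point of $g$. Outside $K$ and its counterpart in $U_-$ we have $H=\epsilon f_\eta$. By (1), the fixed points there are the critical points of $f$ outside $U_+\cup U_-$.

All the fixed points in $K$ lie in the invariant open set $\cO=\{g<1,\ \rho<\delta\}$. On this set, \eqref{eq:flat} gives
\[
H=\epsilon\eta g+(\pi-\eta')\rho+\mathrm{const}.
\]
The time-one map of $\pi\rho$ is the identity. Hence $\phi_H$ agrees on $\cO$ with the time-one map $\phi_G$ of
\[
G=\epsilon\eta g-\eta'\rho,
\]
which is concave in $\xi$. The function
\[
G'(b,\xi)=\epsilon\eta\,S(b,\ell\xi/\sqrt\delta)
\]
agrees with $G$ outside a compact subset of $\cO$. So its flow preserves $\cO$, and $\phi_G^{-1}\phi_{G'}$ is generated by a Hamiltonian with compact support in $\cO$. Extend this diffeomorphism by the identity, and let
\[
\phi=\phi_H\circ(\phi_G^{-1}\phi_{G'}).
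\]
This is a Hamiltonian diffeomorphism of $M$ which equals $\phi_{G'}$ on $\cO$ and $\phi_H$ elsewhere.

The function $G'$ is $\eta$ times a fixed Morse function. For small $\eta$, the fixed points of $\phi_{G'}$ in $\cO$ are therefore the critical points of $G'$, and they are non-degenerate. They correspond to the critical points of $S$. Make the same modification in $U_-$, and apply Proposition \ref{prop:normal}(4).
\end{proof}

\section{Floer chains and the lower bound}\label{sec:lower}

For Hamiltonian images of the zero section, the next result is due to Laudenbach and Sikorav \cite{LS,Sikorav}. The general case is the argument of \cite[Section 4]{AK}, applied to two Lagrangians instead of one; see also \cite{Kim}. Section numbers for \cite{AK} refer to its first arXiv version.

\begin{proposition}\label{prop:lower}
Transverse closed exact Lagrangians $L_0,L_1\subset T^*N$ meet in at least $\must(N)$ points.
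\end{proposition}

\begin{proof}
Let $R=\Z[\pi_1(N)]$. With suitable brane structures, each $L_i$ is Floer-theoretically equivalent to the zero section \cite[Section 4]{AK}. The Floer complex $CF_*(L_0,L_1;R)$ is a based complex whose rank is the number of intersection points. Its simple equivalence class is invariant under Hamiltonian isotopy \cite[Section 3]{AK}; this kind of invariance goes back to Sullivan \cite{Sullivan}.

Choose a Morse function $w$ on $N$ with distinct critical values. Let $\phi_w$ be the time-one flow of its pullback to $T^*N$, and let $\psi^r$ be dilation of the fibres by $r$. Multiplication by the two equivalences gives a chain homotopy equivalence
\begin{equation}\label{eq:compare}
CF_*(\psi^rL_0,\phi_w\psi^rL_1;R)\longrightarrow CF_*(N,\phi_wN;R).
\end{equation}
For small $r$, each generator on the left lies near a critical point of $w$, and its action is close to that of the corresponding generator on the right. The equivalences, their inverses, and the cochains which show that they are inverse all have action $O(r)$.

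Filter both sides by action, cutting halfway between consecutive critical values. Then \eqref{eq:compare} induces an equivalence on each graded piece. The curves which contribute to a graded piece have area tending to zero with $r$. By the monotonicity lemma of \cite[Appendix A]{AK}, the paths which determine their weights in $\pi_1(N)$ can be deformed into a contractible neighbourhood of the critical point.

Each graded piece of \eqref{eq:compare} is thus obtained from a map over $\Z$ by extension of scalars, and has trivial torsion. Torsion is additive in filtrations, so \eqref{eq:compare} is a simple equivalence. Its target is a Morse complex of $N$. Hence $CF_*(L_0,L_1;R)$ has rank at least $\must(N)$.
\end{proof}

\section{The two Morse numbers differ}\label{sec:differ}

The gap between $\mu$ and $\must$ comes from groups which need more generators than their augmentation ideals do. This mechanism is due to Damian \cite{Damian}, and powers of a perfect group were shown to have this property in \cite{CGK}. We need a version which allows a free abelian factor.

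We use the following theorem of Eisenbud and Evans \cite[Theorem B]{EE}. Let $R$ be a ring which is a finite module over a central Noetherian subring of Krull dimension $e$. Let $I$ be a finitely generated $R$-module whose localisation at each maximal ideal of this subring is generated by $t$ elements. Then any list of $c>t+e$ generators of $I$ can be changed by elementary transformations so that the first $c-1$ of them generate. For $I=R$, this implies that a unimodular vector in $R^c$ becomes a basis element after elementary base changes, provided that $c>e+1$.

\begin{proposition}\label{prop:gap}
If $\pi_1(N)\cong A_5^m\times\Z^r$, then
\[
\must(N)\leq\mu(N)-2\,(\log_{60}m-2r-3).
\]
\end{proposition}

\begin{proof}
Write $\pi=\pi_1(N)$. The ring $R=\Z[\pi]$ is finite over the central subring $\Z[\Z^r]$, which has dimension $e=r+1$. Let $I\subset R$ be the augmentation ideal. We first show that we may take $t=r+2$.

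The quotient of $R$ by a maximal ideal of $\Z[\Z^r]$ is a finite ring. By Nakayama's lemma, it suffices to show that $|\Hom_R(I,V)|\leq|V|^{r+2}$ for every finite simple module $V$. Now $\Hom_R(I,V)$ is the group of $1$-cocycles $z\colon\pi\to V$.

Suppose that some factor $A_5$ acts non-trivially on $V$. Since it is normal and $V$ is simple, it fixes no non-zero vector. A cocycle which vanishes on this factor takes values in the fixed vectors, so it is zero. As $A_5$ has two generators, there are at most $|V|^2$ cocycles. If instead $A_5^m$ acts trivially, every cocycle vanishes on it, because it is perfect. There are then at most $|V|^r$ cocycles. This proves the claim.

Take a Morse function with $\mu(N)$ critical points. It has a single minimum, since otherwise a pair could be cancelled. Let $C$ be its complex, and $c_j=\rk C_j$. The group $\pi$ is generated by $c_1$ elements and has at least $m$ homomorphisms to $A_5$. Hence $c_1\geq\log_{60}m$.

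Suppose that $c_1>2r+3$. The basis of $C_1$ maps to a list of generators of $I\subset C_0=R$. After elementary base changes the last generator is redundant, and after further ones the last basis element $x$ is a cycle. Since $H_1(C)=0$, we have $x=\partial y$ for some $y\in C_2$, and $y$ is unimodular. Tensoring with the trivial module $\Q$ shows that $c_2\geq c_1-r>e+1$. So we can make $y$ a basis element.

The quotient of $C$ by $x$ and $y$ is simply equivalent to $C$, and both $c_1$ and $c_2$ have dropped by one. Repeat this until $c_1\leq 2r+3$.
\end{proof}

The following construction is in the spirit of Gompf's examples \cite{Gompf}.

\begin{lemma}\label{lem:kahler}
For every finite group $\Gamma$ and every even $n\geq 4$, there is a closed K\"ahler manifold $(M,\omega)$ of real dimension $n$ with $\pi_1(M)\cong\Gamma\times\Z^n$ and $\omega|_{\pi_2(M)}=0$.
\end{lemma}

\begin{proof}
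By taking products with tori, we reduce to $n=4$. Serre \cite{Serre} constructed a smooth projective surface $X$ with fundamental group $\Gamma$. Let $A$ be an abelian surface, and let $\cL_X$ and $\cL_A$ be very ample line bundles on $X$ and $A$. Let $M\subset X\times A$ be the common zero set of two general sections of $\cL_X^2\boxtimes\cL_A$. By the theorems of Bertini and Lefschetz, $M$ is a smooth surface with fundamental group $\Gamma\times\Z^4$.

Any three points of $X$ impose independent conditions on sections of $\cL_X^2$. So the pairs of such sections which vanish on a common curve have codimension at least $3$. For each $a\in A$, restriction of sections to $X\times\{a\}$ is onto. Since $\dim A=2$, it follows that $M$ meets every $X\times\{a\}$ in a finite set.

Thus $M\to A$ is finite, and the pullback of $\cL_A$ is ample. Take a K\"ahler form in its first Chern class. It vanishes on $\pi_2(M)$ because $\pi_2(A)=0$.
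\end{proof}

\appendix
\section{The splitting lemma}

The following is the smooth analogue of Cieliebak's splitting of subcritical Stein manifolds \cite{Cieliebak}. It is the source of our assumptions on dimensions.

\begin{lemma}\label{lem:split}
Let $U$ be a handlebody of dimension $n=m+k$ with handles of index at most $3$, where $m\geq 6$ and $k\geq 1$. After an isotopy of its attaching maps, $U$ is the product of $D^k$ with a handlebody of dimension $m$, handle by handle.
\end{lemma}

\begin{proof}
The claim is clear for the $0$-handles. Suppose that the union of the handles of index less than $j$ is $V\times D^k$, where $1\leq j\leq 3$. The $j$-handles are attached along a framed link of $(j-1)$-spheres in $\partial(V\times D^k)$.

The handlebody $V$ has a spine of dimension at most $j-1$. The product of this spine with $S^{k-1}$ has codimension at least $m-j+1>j-1$ in $\partial(V\times D^k)$. So we can move the link off this product, and then into $\partial V\times D^k$. Since $2(j-1)<m-1$, the link is homotopic there to an embedded link in $\partial V\times\{0\}$. Since $2(j-1)+2\leq n-1$, it is isotopic to that link.

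The normal bundle of each sphere has rank $n-j$. It contains two $k$-frames: the last $k$ vectors of the framing, and the coordinate directions of $D^k$. The Stiefel manifold of $k$-frames in $\R^{n-j}$ is $(m-j-1)$-connected, and $m-j-1\geq j-1$. We can therefore deform the framing until the two $k$-frames agree. Each $j$-handle is then the product of $D^k$ with a $j$-handle attached to $V$.
\end{proof}

\end{document}
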